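# Almost Spanning Trees with Low Worst-Case Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every connected weighted graph on $n$ vertices contains a tree on $(1-\epsilon)n$ of its vertices in which *every* pair of vertices has stretch $(\log n/\epsilon)^{O(1)}$, measured against the distances of the whole graph. The tree does not use the omitted vertices. For polynomially bounded integer lengths the stretch is $\epsilon^{-1}\log^{O(1)}n$, which is optimal up to the power of the logarithm. The proof combines a new kind of cover, in which nearby clusters always intersect, with a sweep that merges light routes into heavy ones.

## 1 Introduction

Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices and positive edge lengths. For a subgraph $H$ write $d_H$ for its shortest path metric, and let $d=d_G$. For a subtree $T$ of $G$, not necessarily spanning, define

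$$\mathrm{stretch}(T)=\max_{u\ne v\in V(T)}\frac{d_T(u,v)}{d(u,v)}.$$

Every spanning tree of the $n$-cycle has stretch $n-1$. The theory of low stretch trees has avoided this obstacle in two ways.

The first is to bound the stretch in expectation. This line began with Alon, Karp, Peleg and West [4]. It continued with Elkin, Emek, Spielman and Teng [10], Abraham, Bartal and Neiman [1], and Abraham and Neiman [3]. Hajiaghayi [13] recently obtained the optimal bound $O(\log n)$.

The second is to give up on some vertices. For metrics this is the metric Ramsey problem [7, 14]. For graphs, Abraham, Chechik, Elkin, Filtser and Neiman [2] construct a spanning tree in which $n^{1-1/k}$ good vertices have stretch $O(k\log\log n)$ to all others. This is the closest earlier result. In that tree the good vertices reach each other through bad ones, about which nothing is promised. Deleting the bad vertices may disconnect the tree, and keeping them leaves its stretch unbounded.

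We show that the bad vertices can be dispensed with altogether.

**Theorem 1.** *Let $r\in V$ and $0<\epsilon<1$. In each of the following cases there is a distribution over subtrees $T\ni r$ such that $\Pr[v\in T]\ge1-\epsilon$ for every $v\in V$, and every tree in the support satisfies the stated bound.*

1. *If the lengths are integers in $[1,W]$, then $\mathrm{stretch}(T)=O(\epsilon^{-1}\log^{8}(nW))$.*
2. *For arbitrary lengths, $\mathrm{stretch}(T)=O(\epsilon^{-2}\log^{12}n)$.*

*In particular, some such tree has at least $(1-\epsilon)n$ vertices.*

We know of no earlier polylogarithmic bound, even for a subtree on a constant fraction of the vertices of an unweighted graph. Benjamini and Schramm [8] found undistorted subtrees in infinite graphs of positive Cheeger constant. Theorem 1 assumes nothing about the graph and keeps almost all of it.

**Remark 1.** *Stretch $\Omega(\epsilon^{-1}\log(\epsilon n))$ is necessary for unweighted graphs (Appendix B), so the dependence on $\epsilon$ in part 1 is right. We do not determine the power of the logarithm. We also leave open whether constant stretch is possible on $n^{1-\epsilon}$ vertices.*

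### 1.1 Techniques

In a Ramsey spanning tree, a good vertex must be far from the cluster boundaries at all scales. Here the same is needed along its entire route to the root. This raises two difficulties.

**Connecting paths create new conflicts.** If two branches pass close to each other, we must join them or delete one. The joining path may pass close to a third branch, and so on without end. We resolve all these conflicts in advance, by covering the graph with connected sets of bounded diameter such that any two nearby sets intersect. The cover is grown from the strong sparse partition of Filtser [11].

**Routes are long.** A route meets far too many small clusters to risk deletion, or take a long detour, at each one. We sweep toward the root, carrying the mass of the vertices along, and cut off one cluster at a time. A nearly heaviest route of the cluster passes straight through it. Deletions and long detours are charged to the other routes. Their mass grows by a constant factor, so each vertex is charged $O(\log n)$ times per scale.

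Several ingredients of the sweep are borrowed. A path favored by the recursion is a *highway* in the sense of [1]. Clusters that grow together with their highway, and whose removal leaves the remaining root paths intact, are modeled on the petals of [3]. Busch et al. [9] use ranks to decide which highway continues through a cluster. Our stopping rule is region growing [6], in a two-sided form like that of [2].

### 1.2 Applications

Let $T$ be a tree from Theorem 1, with stretch $D$.

*Ramsey spanning trees with a connected good set.* Extend $T$ to a spanning tree $T'$ by a shortest path forest grown from $V(T)$. For $u\in V(T)$ and any $v\in V$,
$$d_{T'}(u,v)\le d(v,T)+D\,\bigl(d(v,T)+d(u,v)\bigr)\le(2D+1)\,d(u,v).$$
So the good vertices of a Ramsey spanning tree can be required to form a subtree.

*Induced subgraphs with tree spanners.* The induced subgraph $G[V(T)]$ is connected, and $T$ is a spanning tree of it with maximum stretch at most $D$. By contrast, the largest induced tree of a connected $K_4$-free graph can have only $O(\log n)$ vertices [12].

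*Retractions.* View the edges as intervals. The identity map from $(T,d)$ to $(T,d_T)$ is $D$-Lipschitz. A finite metric tree is hyperconvex, so Lipschitz maps into it extend with the same constant [5]. Hence every connected graph has a $D$-Lipschitz retraction onto a tree that contains almost all of its vertices.

### 1.3 Structure of the Paper

Section 2 constructs the covers. Section 3 defines the structure kept at each scale, states the main lemma, and derives part 1 of Theorem 1. Section 4 proves the main lemma. Appendix A proves part 2, and Appendix B gives the lower bound.

## 2 Touching Covers

We first fix some conventions. Logarithms are base 2.

Scaling and rounding changes distances by a factor of at most 2, so we may assume integer lengths. Subdivide all edges into unit edges. From now on $G$ is the subdivided graph, and $n$ still counts the *original* vertices. For a vertex set $Z$, let $d_Z$ be the metric of $G[Z]$. The diameter of $Z$ in this metric is its *strong diameter*.

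Put $N=2nW$ for part 1 and $N=2n$ for part 2, and let $L=\lceil\log N\rceil$.

**Lemma 1.** *There is an integer $\kappa=O(L^2)$ with the following property. For every integer $\delta\ge1$, the vertices of $G$ can be covered by sets of strong diameter at most $\kappa\delta$, called* bodies, *such that any two bodies at distance at most $\delta$ intersect.*

*Proof.* We use the following theorem of Filtser [11]. There are integers $\alpha,\tau=O(\log n)$ such that, for every $\rho>0$, every weighted $n$-vertex graph has a partition into clusters of strong diameter at most $\rho$ in which every ball of radius $\rho/\alpha$ meets at most $\tau$ clusters. Assume $\tau\ge4$, and apply this to the original graph with $\rho=8\alpha\tau\delta$.

Extend the partition to the subdivision as follows. A subdivision vertex within distance $\rho$ of an endpoint of its edge joins the cluster of the nearer endpoint. The rest of each edge is cut into intervals of $\rho$ vertices, with at most one shorter interval. The resulting *cells* have strong diameter at most $3\rho$.

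Every ball of radius $2\tau\delta$ meets at most $\tau$ cells. Indeed, if it contains an original vertex $v$, then each of its vertices shares a cell with an original vertex within distance $8\tau\delta$ of $v$. Otherwise it is a subpath of one edge, has at most $\rho$ vertices, and meets at most four cells.

Start with the cells as bodies, and give each vertex rank 0 in its own body. While two disjoint bodies $B,B'$ are at distance at most $\delta$, add to $B$ a shortest path from $B$ to $B'$. If the path starts at a vertex of rank $i$ in $B$, give its new vertices rank $i+1$ in $B$. Each step creates a new intersecting pair, so the process ends.

Suppose that rank $\tau$ is assigned, and consider the first time this happens, say in $B$. Tracing back gives $\tau$ successively added paths, all within distance $\tau\delta$ of a vertex $x$ of the cell of $B$. Each was aimed at a body disjoint from $B$ at that time, so their $\tau$ target bodies are distinct. Each path ends within distance $\tau\delta$ of the cell of its target. Thus the ball of radius $2\tau\delta$ around $x$ meets $\tau+1$ cells, a contradiction.

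All ranks are therefore below $\tau$, and the bodies have strong diameter at most $3\rho+2\tau\delta$. ∎

## 3 Scaffolds

Fix nonnegative integer masses $\mu(v)$ on the original vertices, with total $M$ satisfying $1\le M\le2n$. Vertices of positive mass are *terminals*. We will find a subtree that contains $r$, has the required stretch, and misses mass at most $\epsilon M$.

This suffices for Theorem 1. Given a probability vector $\pi$ on the original vertices, use $\mu(v)=\lceil n\pi(v)\rceil$ and $\epsilon/2$ in place of $\epsilon$. The tree then misses $\pi$-measure at most $\epsilon$, and the minimax theorem gives the distribution.

**Definition 1** (scaffold). *A* scaffold *is a rooted tree of connected vertex sets, called* pieces. *Each piece $Z$ has a* portal *$p_Z\in Z$. The portal of the root piece is $r$, and every other portal also belongs to the parent piece. Some terminals are* retained, *each being assigned to a piece that contains it. Every leaf piece is assigned a terminal.*

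*The scaffold has* radius *$\Delta$ if $d_Z(u,p_Z)\le\Delta$ for all pieces $Z$ and all $u\in Z$. It has* gap *$\sigma$ if the following hold.*

- **(G1)** *If $u\in Z$, $u'\in Z'$, $Z\ne Z'$ and $d(u,u')<\sigma$, then one piece is a child of the other. The portal $p$ of the child satisfies $d_Z(u,p),\,d_{Z'}(u',p)\le d(u,u')$.*
- **(G2)** *Let $Z$ be a child of $Y$. The vertices of $Y$ at distance less than $\sigma$ from $p_Z$ lie on one shortest path of $G$ that starts at $p_Z$ and is contained in $Y$. The portal of $Y$, its terminals, and the portals of its other children are at distance at least $\sigma$ from $p_Z$.*

Condition (G2) is used only in Appendix A.

A *point* of a scaffold is a pair $(u,Z)$ with $u\in Z$. It lies *under* a piece $Y$ if $Z$ is $Y$ or a descendant of $Y$. In that case let $Z=Z_0,Z_1,\dots,Z_m=Y$ be the chain of parents. The *route length* of the point to $Y$ is
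$$d_{Z_0}(u,p_{Z_0})+\sum_{i=1}^m d_{Z_i}(p_{Z_{i-1}},p_{Z_i}).$$

Set
$$\eta=\frac{\epsilon}{10L^2},\qquad t=\lceil L/\eta\rceil+2,\qquad k=L+2t.$$
For a scale $\delta$, always a positive multiple of 8, set
$$R=\kappa\delta,\qquad \ell=20R,\qquad \Lambda=(L+1)(k+1)\ell.$$
Thus $R/\delta=O(L^2)$ and $\Lambda/\delta=O(L^6/\epsilon)$.

**Lemma 2.** *A scaffold of gap greater than $2R$ can be turned into a scaffold of gap $\delta/8$ and radius $2\Lambda$ with the following properties.*

1. *The retained mass drops by at most $2\eta LM$.*
2. *Every old piece $Y$ has an associated new piece $Y^+$. Every new point has an* anchor, *which is an old point at distance at most $2R$ from it. If the anchor lies under $Y$ with route length $\lambda$, then the new point lies under $Y^+$ with route length at most*
$$\lambda+\min\{\lambda/L,\ 2NR\}+6\Lambda.$$

We apply the lemma at the scales $\delta_j=8\Gamma^j$, where $\Gamma\ge200\kappa$ is an integer. Write $R_j,\Lambda_j$ for the corresponding parameters. Let $J$ be least such that $\delta_J\ge16\,\mathrm{diam}(G)$. The scaffold at level $J$ has a single piece, all of $G$, and retains every terminal. For $j=J-1,\dots,0$, level $j$ is obtained from level $j+1$ by Lemma 2 with $\delta=\delta_j$.

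Level 0 has gap 1. By (G1), two of its pieces intersect only if they are child and parent, and then only in the portal of the child. Take a shortest path tree from the portal in each piece. Their union is a tree $T$.

**Claim 3.** $\mathrm{stretch}(T)=O(\Gamma L^6/\epsilon)$.

*Proof.* Let $u\ne v$ be vertices of $T$, and let $j\ge1$ be least such that $d(u,v)\le\delta_j/16$. Regard $u,v$ as points of level 0 and follow their anchors up to level $j$. Each moves by at most $2\sum_{i<j}R_i\le\delta_j/50$. The resulting points are at distance less than $\delta_j/8$. By (G1) they lie under a common piece, with route lengths at most $4\Lambda_j$.

Now descend the levels using Lemma 2(2). The two points stay under a common piece. Use the term $\lambda/L$ in the first $L$ steps and the term $2NR_i$ afterwards. At level 0 the route lengths are at most
$$(1+1/L)^L\Bigl(4\Lambda_j+6\sum_{i<j}\Lambda_i\Bigr)+2N\sum_{i<j-L}R_i=O(\Lambda_j),$$
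since $N\le2^L$. Hence $d_T(u,v)=O(\Lambda_j)$, while $d(u,v)>\delta_j/(16\Gamma)$. ∎

Prune $T$ to the smallest subtree containing $r$ and the retained terminals. The result is a subdivision of a subtree of the original graph, and its stretch is no larger.

*Proof of Theorem 1, part 1.* Take $\Gamma=200\kappa$. The stretch is $O(L^8/\epsilon)$ by Claim 3. Since $\mathrm{diam}(G)\le N$, we have $J\le L$. The lost mass is at most $2\eta L^2M\le\epsilon M$. ∎

## 4 Refining a Scaffold

This section proves Lemma 2. Fix bodies of strong diameter at most $R$, as given by Lemma 1.

**The route tree.** For an old piece $Z$, let $\hat Z$ be the union of the bodies that meet $Z$. Take a shortest path tree of $G[\hat Z]$ rooted at $p_Z$. Keep only its paths to the terminals of $Z$ and to the portals of the children of $Z$. Call this the *part* of $Z$, and call its root $q_Z$.

Take disjoint copies of the parts. Join each $q_Z$, by an edge of length zero, to the copy of $p_Z$ in the part of the parent. This gives a rooted tree $F$, whose vertices we call *nodes*. We use the following notation.

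- $\bar v$ is the vertex of $G$ represented by the node $v$.
- $h(v)$ is the *depth* of $v$, that is, its distance in $F$ from the root.
- $F_Z$ is the subtree of $F$ rooted at $q_Z$.
- For $v$ in the part of $Z$, $\beta(v)$ is a fixed body that contains $\bar v$ and meets $Z$.

Every node counts as its own ancestor and descendant. Two nodes $v,w$ *touch* if $\beta(v)\cap\beta(w)\ne\emptyset$. Otherwise their bodies are more than $\delta$ apart.

**Claim 4.** *If $v,w$ touch, then $|h(v)-h(w)|\le6R$. If moreover $v\in F_Z$ and $w\notin F_Z$, then $h(v)\le h(q_Z)+3R$ and $d(\bar w,p_Z)\le3R$.*

*Proof.* If both nodes are in the part of one piece $Y$, then $d_{\hat Y}(\bar v,\bar w)\le2R$.

Otherwise they are in the parts of different pieces $Y,Y'$. Choose $u\in\beta(v)\cap Y$ and $u'\in\beta(w)\cap Y'$. Then $d(u,u')\le2R$. By (G1) the pieces are child and parent, and the portal $p$ of the child satisfies $d_{\hat Y}(\bar v,p),\,d_{\hat Y'}(\bar w,p)\le3R$. The two copies of $p$ have the same depth, which gives the first assertion. In the second assertion the child must be $Z$, so $p=p_Z$. ∎

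**The sweep.** Place a *token* on the node of each retained terminal, carrying its mass. We identify a token with its node and write $\mu$ for its mass. A node is *live* if it is an ancestor of a current token. Figure 1 describes the algorithm.

> While the largest depth $H$ of a token exceeds $\Lambda$:
>
> 1. Let the *seed* $s$ be a token of depth $H$.
> 2. Let $W_0=\{s\}$. For $i=0,\dots,k-1$:
>    - Let $A_i$ consist of the ancestors of $s$ within $F$-distance $(i+1)\ell$ of $s$, together with, for each $v\in W_i$, the ancestors of $v$ within $F$-distance $3R$ of $v$.
>    - Let $W_{i+1}$ consist of the live nodes that have an ancestor touching a node of $A_i$.
> 3. If $W_k$ contains a token of mass greater than $2\mu(s)$, make it the seed and return to step 2.
> 4. Let $\nu_i$ be the total mass of the tokens in $W_i$ other than $s$. If $\nu_1=0$, set $i=0$. Otherwise choose $L\le i<k$ with
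> $$\nu_{i+1}-\nu_i\le\eta\min\{\nu_i,\ \nu_k-\nu_{i+1}\}.\tag{1}$$
> 5. The *highway* is the path of ancestors of $s$ within $F$-distance $(i+1)\ell$ of $s$. Form a *petal* $P$, the union of $W_i$ and the highway. Let $o_P$ be the end of the highway nearer to the root.
> 6. Remove all tokens in $W_{i+1}$. Those in $W_i$ are *absorbed* by $P$, and the others are *discarded*. Put a new token on $o_P$, carrying the absorbed mass.
>
> Finally, form a *last* petal that consists of all live nodes and absorbs all remaining tokens.

Figure 1: the `sweep` algorithm

A petal formed with $i\ge1$ is *thick*. All others, including the last, are *thin*. A thick petal reduces the number of tokens, so there are at most $N$ thick petals.

We have $W_i\subseteq A_i\subseteq W_{i+1}$ and $P\subseteq A_i$. Consequently, forming $P$ removes every token that is a descendant of a node of $A_i$. The set of live nodes only shrinks. The sum of the token depths decreases in each iteration, so the sweep ends.

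Step 3 changes the seed at most $L$ times per iteration, since its mass more than doubles each time. By Claim 4 and induction,
$$h\ge h(s)-i\ell-6R\ \text{ on }W_i,\qquad h\ge h(s)-(i+1)\ell\ \text{ on }A_i.\tag{2}$$
Hence all depths in $W_k$ lie in $[H-\Lambda,H]$. In particular the highway does not reach the root, and $h(o_P)=h(s)-(i+1)\ell$. Depths within any one petal, including the last, differ by at most $\Lambda$.

The *parent* of a petal $P$ is the petal, if any, that absorbs $o_P$. A petal *survives* if it is the last one or its parent survives. We retain the terminals whose initial tokens are absorbed by surviving petals.

### 4.1 Bounding the lost mass

**Claim 5.** *An index satisfying (1) exists whenever $\nu_1>0$. The total discarded mass is at most $2\eta LM$.*

*Proof.* The $\nu_i$ are nondecreasing integers bounded by $N$, and $(1+\eta)^{t-1}>N$.

Suppose that $\nu_{L+t}\le\nu_k/2$. Since $\nu_L\ge1$, some $i\in[L,L+t)$ has $\nu_{i+1}\le(1+\eta)\nu_i$. For this $i$ the minimum in (1) is $\nu_i$.

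Otherwise, some $i\in[L+t,k)$ has $\nu_k-\nu_i\le(1+\eta)(\nu_k-\nu_{i+1})$. For if not, then $\nu_k-\nu_{k-1}\ge1$ and $\nu_k-\nu_{L+t}\ge(1+\eta)^{t-1}$. For this $i$ the minimum in (1) is $\nu_k-\nu_{i+1}$.

Only thick petals discard mass, each at most $\eta\nu_i$. A token counted in $\nu_i$ has mass at most $2\mu(s)$, so it becomes part of a token at least $3/2$ times as heavy. Each unit of mass is therefore counted at most $2L$ times. ∎

This proves Lemma 2(1).

### 4.2 Separating the petals

**Claim 6.** *Let $v\in W_i$, where $1\le i\le k$. There is a walk inside $W_i$ from $v$ to an ancestor $w$ of $s$, each step of which is an edge of $F$ or a touching pair. It yields a path from $\bar v$ to $\bar w$ in $\bigcup_{x\in W_i}\beta(x)$ of length at most $h(v)-h(w)+14Rk$.*

*Proof.* Move from $v$ toward the root until reaching a node that touches a node $x\in A_{i-1}$, and step to $x$. If $x$ is an ancestor of $s$, stop. Otherwise move at most $3R$ away from the root to a node of $W_{i-1}$, and repeat. All nodes visited lie in $W_i$.

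For each step consider its length plus its change in depth. This is zero for a step toward the root. A touching step is realized inside two intersecting bodies, so it contributes at most $2R+6R$. The move away from the root contributes at most $6R$. There are at most $k$ rounds. ∎

The *stem* of a petal $P$ consists of its highway nodes of depth at most $h(o_P)+6R$. The last petal has no stem. By (2),
$$h(v)\ge h(o_P)+14R\quad\text{for all }v\in W_i,\tag{3}$$
so the stem is disjoint from $W_i$.

**Claim 7.** *Let $P,Q$ be surviving petals, with $P$ formed before $Q$. Suppose that $v\in P$ touches $w\in Q$. Then $Q$ is the parent of $P$ and $v$ is in the stem of $P$. Moreover, $w$ is an ancestor of $o_P$ and is not in the stem of $Q$.*

*Proof.* The node $w$ was live when $P$ was formed, so all its descendant tokens were in $W_{i+1}$ and were removed. Since $w$ stays live, $o_P$ is a descendant of $w$, and it is then the only such token. We have $h(w)\le h(o_P)\le h(v)$. Claim 4 gives
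$$h(v)\le h(o_P)+6R,\qquad h(w)\ge h(o_P)-6R.$$
By (3), $v$ is in the stem.

Let $P'$ be the parent of $P$. A petal containing $w$ removes $o_P$ if that token is present, so $Q$ is not formed before $P'$. If $P'$ is the last petal, we are done. Otherwise (3), applied to $P'$, gives
$$h(w)\ge h(o_P)-6R\ge h(o_{P'})+8R.$$
So $w$ is not live after $P'$ is formed, and $Q=P'$. The same inequality shows that $w$ is not in the stem of $Q$. ∎

**The new pieces.** The *core* $C(P)$ of a surviving petal consists of the vertices $\bar v$ for $v\in P$ outside the stem. If $P$ is thick, the core also includes the bodies $\beta(v)$ for $v\in W_i$. It is connected by Claim 6. Let $S(P)$ be the image of the stem in $G$.

By Claim 7, for distinct surviving petals $P,Q$ the following pairs of sets are more than $\delta$ apart:

- $C(P)$ and $C(Q)$;
- $S(P)$ and $S(Q)$;
- $S(P)$ and $C(Q)$, unless $Q$ is the parent of $P$.

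Let $Q$ be the parent of $P$, and put $f=d(\cdot,C(Q))$. Follow the highway of $P$ from its seed. The value of $f$ exceeds $\delta$ before the stem, changes by at most 1 per step, and is 0 at $\bar o_P$. Let $a_P$ be the first node with $f(\bar a_P)=\delta/4$. It lies in the stem.

Let $\gamma_P$ be a shortest path in $G$ from $\bar a_P$ to $C(Q)$, with midpoint $p_P$ and endpoint $b_P\in C(Q)$. The *link* of $P$ is the image of the stem up to $a_P$, followed by $\gamma_P$.

The new piece $Z(P)$ is the union of

- the core $C(P)$;
- the link of $P$ up to $p_P$;
- for each child $P'$, the half of $\gamma_{P'}$ from $p_{P'}$ to $b_{P'}$.

Its portal is $p_P$. The last petal has no link, and its portal is $r$. The terminals whose initial tokens $P$ absorbed are assigned to $Z(P)$. The seed of $P$ is such a token or comes from a child, so every leaf piece has a terminal.

**Claim 8.** *The new scaffold has gap $\delta/8$.*

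*Proof.* The link of $P$ lies within distance $\delta/4$ of $S(P)$. Hence distinct links are more than $\delta/2$ apart. The link of $P$ is also more than $3\delta/4$ from every core except those of $P$ and its parent.

Let $u,u'$ lie in different pieces, with $d(u,u')<\delta/8$. By these separations, up to symmetry there is a petal $P$ with parent $Q$ such that:

- $u$ is in $C(P)$ or in the link of $P$ up to $p_P$;
- $u'$ is in $C(Q)$ or in the second half of $\gamma_P$.

Then $f(u)\ge\delta/8\ge f(u')$. Since $f$ is 1-Lipschitz, $f(u)<\delta/4$ and $f(u')>0$. So both vertices lie on the shortest path $\gamma_P$, on opposite sides of $p_P$. This proves (G1).

Taking $u=p_P$ proves the first half of (G2). For the second half, the terminals and other portals in question lie in $C(Q)$ or on other links. ∎

### 4.3 Bounding the route lengths

Put $g(P)=h(a_P)-\delta/8$, and put $g=0$ for the last petal. Let $v\in P$ be outside the stem. Following the highway and the link gives
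$$d_{Z(P)}(\bar v,p_P)\le h(v)-g(P)\tag{4}$$
if $v$ is on the highway. The same bound holds for every node of the last petal. For any other $v$, Claim 6 gives (4) with $14Rk$ added.

Every vertex of $Z(P)$ either lies on the way from the seed to the portal, or is within distance $R+\delta/8$ of such a $\bar v$ inside $Z(P)$. Therefore the radius is at most $\Lambda+14Rk+2R\le2\Lambda$.

**Claim 9.** *Let $Q$ be the parent of a surviving petal $P$. Then $g(P)\ge g(Q)$, and $d_{Z(Q)}(p_P,p_Q)\le g(P)-g(Q)+e$, where*

$$e=\begin{cases}0&\text{if $Q$ is thin,}\\ 2R&\text{if $Q$ is thick and $o_P$ is its seed,}\\ 16Rk&\text{otherwise.}\end{cases}$$

*In the second case $g(P)-g(Q)\ge L\ell$.*

*Proof.* There is a node $w\in Q$ outside the stem with $b_P\in\beta(w)$. If $Q$ is thin, we can take $b_P=\bar w$. Since $d(\bar a_P,b_P)=\delta/4$, the nodes $a_P$ and $w$ touch. By Claim 7, $w$ is an ancestor of $o_P$, and hence of $a_P$.

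If $Q$ is thin, then $\delta/4=d(\bar a_P,\bar w)\le h(a_P)-h(w)$. By (4),
$$d_{Z(Q)}(p_P,p_Q)\le\delta/8+h(w)-g(Q)\le g(P)-g(Q).$$

Suppose that $Q$ is thick. Then $g(P)\ge g(Q)$ by (3). We reach $\bar w$ from $p_P$ at cost at most $\delta/8+R$, and $h(w)\le g(P)+\delta/8$. If $o_P$ is the seed, then $w$ is on the highway of $Q$ and (4) applies. In that case $i\ge L$ also gives $g(P)-g(Q)\ge(L+1)\ell-6R\ge L\ell$. If $o_P$ is not the seed, we pay at most $14Rk$ more. ∎

Next we show that routes which had merged in the old scaffold also merge in the new one.

**Claim 10.** *Let $Y$ be an old piece, and let $P$ be a petal other than the last. If $P$ meets $F_Y$ and $o_P\notin F_Y$, then no token remains in $F_Y$ after $P$ is formed.*

*Proof.* It suffices to show that $q_Y\in A_i$. If the seed is in $F_Y$, then $q_Y$ is on the highway.

Otherwise the highway avoids $F_Y$, so $W_i$ meets $F_Y$, and the walk of Claim 6 leaves $F_Y$. If it leaves by an edge of $F$, then $q_Y\in W_i$. If it leaves by a touching step from a node $v$, then $h(v)\le h(q_Y)+3R$ by Claim 4. Again $q_Y\in A_i$. ∎

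*Proof of Lemma 2(2).* Let $P^*$ be the first petal after which $F_Y$ contains no token. No later petal meets $F_Y$. If an earlier surviving petal $P$ meets $F_Y$, then $o_P\in F_Y$ by Claim 10, so the parent of $P$ meets $F_Y$ too. Hence the chain of parents from any surviving petal that meets $F_Y$ reaches $P^*$. Put $Y^+=Z(P^*)$. If $P^*$ does not survive, then no surviving petal meets $F_Y$, and we choose $Y^+$ arbitrarily.

Consider a new point $(u,Z(P))$. By construction there is a node $v\in P$ with $d(u,\beta(v))\le\delta/8$ and $g(P)\le h(v)$. Say $v$ is in the part of the old piece $Z$. Take as the anchor any point $(u^\circ,Z)$ with $u^\circ\in\beta(v)\cap Z$. Its distance from $u$ is at most $2R$.

Suppose the anchor lies under $Y$ with route length $\lambda$. Then $v\in F_Y$ and $h(v)\le h(q_Y)+\lambda+R$. Let $P=P_0,\dots,P_m=P^*$ be the chain of parents. If $m=0$, the new route length is at most $2\Lambda$.

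If $m\ge1$, then $P^*$ contains the node $o_{P_{m-1}}\in F_Y$. So $g(P^*)\ge h(q_Y)-\Lambda-\delta/8$, and
$$g(P_0)-g(P_m)\le\lambda+\Lambda+2R.$$
Sum Claim 9 along the chain.

- The second case occurs at most $\min\{N,\ (\lambda+\Lambda+2R)/(L\ell)\}$ times. It contributes at most $\min\{2NR,\lambda/L\}+\Lambda/5$.
- In the third case the token mass grows by a factor of at least $3/2$, so this case occurs at most $2L$ times. It contributes at most $32RkL\le2\Lambda$.

Adding $2\Lambda$ for the first piece gives the required bound. ∎

## A Arbitrary Edge Lengths

For arbitrary lengths the number of levels is not bounded in terms of $n$, so we cannot sum Lemma 2(1) over the levels. We run the same construction with $\Gamma=400\Lambda/\delta$. Claim 3 gives stretch $O(L^{12}/\epsilon^2)$. It remains to bound the lost mass. At every refinement, the old gap is now $\sigma=50\Lambda$.

**Claim 11.** *In each iteration of the sweep, all tokens of $W_k$ lie in the part of one old piece.*

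*Proof.* Otherwise there is an old piece $Z$, with parent $Y$, such that $W_k$ contains a token in $F_Z$ and a token $x\notin F_Z$. Put $p=p_Z$. All depths in $W_k$ are at least $h(q_Z)-\Lambda$. Hence the proper ancestors of $q_Z$ in $W_k$ have images within distance $\Lambda$ of $p$. By (G2) they lie in the part of $Y$.

The token $x$ is not an ancestor of $q_Z$. For an initial token this follows from (G2). A token created by the sweep never has another token among its descendants.

By Claim 6, $W_k$ is connected by edges of $F$ and touching pairs. Walk in it from $F_Z$ to $x$. Let $w$ be the first node that is neither in $F_Z$ nor an ancestor of $q_Z$. By Claim 4 and the first paragraph, $d(\bar w,p)\le2\Lambda$.

The piece in whose part $w$ lies has a vertex within distance $3\Lambda$ of $p\in Z\cap Y$. By (G1) it is equal or adjacent to each of $Z$ and $Y$, so it is $Y$. Thus $\bar w$ lies on a shortest path of $G[\hat Y]$ to $p_Y$, from a terminal of $Y$ or the portal of another child. By (G2), both ends of this path are at distance at least $\sigma$ from $p$.

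The path therefore has vertices $u_1,u_2$, on either side of $\bar w$, at distance exactly $10\Lambda$ from $p$. Its length between them is at least $16\Lambda$. But each $u_i$ is within $\hat Y$-distance $R$ of a vertex of $Y$, and these two vertices lie on the shortest path of (G2). So $d_{\hat Y}(u_1,u_2)\le4R$, a contradiction. ∎

For a multiset $X$ of positive integers let
$$M_X=\sum_{x\in X}x,\qquad \nu_X=M_X-\max X,\qquad \mathcal H_X=\sum_{x\in X}x\log(M_X/x).$$
Define $\phi(X)=\mathcal H_X\log(M_X\nu_X)$ if $|X|\ge2$, and $\phi(X)=0$ otherwise. Decreasing or deleting an element increases none of $M_X,\nu_X,\mathcal H_X$, and hence does not increase $\phi$.

**Claim 12.** *Let $I\subseteq X$ consist of an element $s$ and other elements of total $a>0$. Let $O\subseteq X\setminus I$ have total $b\ge0$. Suppose all elements of $I\cup O$ are at most $2s$. Let $X'$ be obtained from $X$ by replacing $I$ with its sum. Then*
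$$\phi(X)-\phi(I)-\phi(X')\ge\min\{a,b\}/5.$$

*Proof.* If $I=X$, both sides vanish. Otherwise, since $\mathcal H_X=\mathcal H_I+\mathcal H_{X'}$, the left side equals
$$\mathcal H_I\log\frac{M_X\nu_X}{M_I\nu_I}+\mathcal H_{X'}\log\frac{\nu_X}{\nu_{X'}}.$$
Both ratios are at least 1, because $\nu_I,\nu_{X'}\le\nu_X$. Also $\mathcal H_I\ge a\log(3/2)$ and $\mathcal H_{X'}\ge b\log(3/2)$. It suffices to show that one ratio is at least $4/3$.

This is clear if $M_I\le3M_X/4$. Otherwise $\nu_{X'}=M_X-M_I<M_X/4$. If a largest element of $X$ lies outside $I$, then $\nu_X>3M_X/4$ and the second ratio exceeds 3. If it lies in $I$, then $\nu_X=\nu_I+\nu_{X'}$ and one ratio is at least 2. ∎

*Proof of Theorem 1, part 2.* During a sweep, associate a multiset with each old piece $Y$. It consists of the masses of the tokens in the part of $Y$ and, for each child $Z$, the total token mass in $F_Z$ when this is positive. Associate with each petal already formed the multiset of masses it absorbed. Let $\Phi$ be the sum of $\phi$ over all these multisets.

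By Claim 11, an iteration merges and discards tokens of a single old piece $Y$. If the petal is thick, apply Claim 12 with $I$ the absorbed tokens and $O$ the tokens of $W_k\setminus W_{i+1}$. Together with (1), it shows that merging lowers $\Phi$ by at least $1/(5\eta)$ times the discarded mass. Discarding cannot raise $\Phi$. A thin petal formed in the loop absorbs one token and discards none.

Suppose that the new token leaves the part of $Y$. By Claim 10 no token remains in $F_Y$, and by (G2) the new token lands in the part of the parent. There it replaces the element that stood for $F_Y$, so this move does not change $\Phi$.

When the loop ends, all tokens have depth at most $\Lambda$. By (G2) they lie in the part of the root piece, whose multiset becomes that of the last petal. The multisets of the surviving petals are exactly those with which the next sweep starts.

So $\Phi$ never increases, over all levels. Initially $\Phi\le ML\cdot2L$. The total discarded mass is at most $5\eta\cdot2L^2M=\epsilon M$. ∎

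## B A Lower Bound

This is the usual girth argument. Let $\epsilon\le1/10$. Take a connected cubic graph with $m$ vertices and girth $\Omega(\log m)$, and replace each edge by a path of $s=\lfloor1/(10\epsilon)\rfloor$ edges. The resulting graph has $n\le3ms/2$ vertices and $n+m/2$ edges.

Deleting a vertex lowers the excess of edges over vertices by at most 2. After deleting at most $\epsilon n\le0.15m$ vertices, the excess is still positive. Hence, for every subtree $T$ on at least $(1-\epsilon)n$ vertices, some edge outside $T$ has both ends in $V(T)$. Its stretch is at least the girth minus one, which is $\Omega(\epsilon^{-1}\log(\epsilon n))$.
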